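\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Minimal $L^2$ integrals and the Bergman distance]
{Minimal $L^2$ integrals, cyclic covers and the Bergman distance in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we construct a smooth bounded pseudoconvex domain in $\C^2$, strongly pseudoconvex except at one point, on which the quotient of the Bergman distance by the Kobayashi distance tends to zero along a sequence. The proof combines the concavity of minimal $L^2$ integrals with towers of infinite cyclic covers. As applications, we answer a problem of Chen in the negative, settle the Diederich--Ohsawa question in dimension two, and show that the Bergman metric of a smooth bounded pseudoconvex domain in $\C^2$ can have unbounded curvature.
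\end{abstract}

\maketitle

\section{Introduction}

Lower bounds for the Bergman distance $d^B_\Omega$ are the quantitative form of Bergman completeness (see e.g. \cite{DO,Bl,Chen,CX}). Let $\Omega$ be a bounded pseudoconvex domain with $C^2$ boundary, let $\delta$ be the distance to the boundary, and fix $p_0\in\Omega$. Diederich--Ohsawa \cite{DO} proved that $d^B_\Omega(p_0,\cdot)\ge c\log\log(1/\delta)$ near the boundary, and asked whether
\begin{equation}\label{e:DO}
d^B_\Omega(p_0,p)\ge c\log\frac1{\delta(p)}.
\end{equation}

B\l ocki \cite{Bl} obtained the lower bound $c\log(1/\delta)/\log\log(1/\delta)$. Chen \cite{Chen} extended it to bounded domains of positive hyperconvexity index, that is, domains with a negative continuous plurisubharmonic exhaustion $\varrho\ge-C\delta^\alpha$ for some $\alpha>0$ (for general hyperconvex domains see Chen--Xiong \cite{CX}). He asked (Problem 3 in the arXiv version of \cite{Chen}) whether these domains satisfy
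\begin{equation}\label{e:Chen}
d^B_\Omega(p_0,p)\ge c\,d^K_\Omega(p_0,p),
\end{equation}
where $d^K_\Omega$ is the Kobayashi distance. For $C^2$ boundaries, \eqref{e:Chen} is weaker than \eqref{e:DO}.

On smooth bounded pseudoconvex domains of finite type in $\C^2$, the Bergman and Kobayashi metrics are comparable (Catlin \cite{Cat}), and the Bergman metric has bounded holomorphic sectional curvature (McNeal \cite{McN}). In $\C^3$, Diederich--Forn\ae ss \cite{DF} found a smooth pseudoconvex domain on which the Bergman metric is much \emph{larger} than the Kobayashi metric, and Herbort \cite{He07} found one with unbounded curvature. Edigarian \cite{Ed} recently separated the Carath\'eodory and Kobayashi metrics on a real-analytic domain.

Guan \cite{Guan} proved that minimal $L^2$ integrals on sublevel sets of a plurisubharmonic function have a concavity property, and Guan--Mi--Yuan \cite{GMY} extended it to modules at boundary points and to vector bundles. Concavity compares the Bergman kernel of a domain with that of a sublevel set, with a sharp constant that does not depend on the shape of either. We apply it to thin tubes around very long complex curves, and show that \eqref{e:DO} and \eqref{e:Chen} both fail in $\C^2$.

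\subsection{Invariant metrics}
For a complex manifold $Z$, let $A^2(Z)$ be the space of square integrable holomorphic forms of top degree. The Bergman kernel $K_Z=\sup|f|^2/\|f\|^2$ is a volume form, which we identify with a function in given coordinates. Where $K_Z>0$, the Bergman metric is $b_Z(\xi)=(\partial\bar\partial\log K_Z(\xi,\bar\xi))^{1/2}$. The Kobayashi--Royden metric is denoted by $\kappa_Z$. The distances $d^B_Z$ and $d^K_Z$ are the integrated forms of $b_Z$ and $\kappa_Z$. We write $\Delta_r=\{|u|<r\}$ and $\HH=\{\re u<0\}$.

\subsection{Main result: Bergman distance and Kobayashi distance}

\begin{Theorem}\label{t:main}
There exist a bounded domain $\Omega\subset\C^2$ with $C^\infty$ boundary and a point $o\in\partial\Omega$ such that $\Omega$ has a smooth defining function which is strictly plurisubharmonic on $\overline\Omega\setminus\{o\}$, and the following hold.

$(1)$ There are $p_0\in\Omega$ and a sequence $p_k\to o$ in $\Omega$ with
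$$\lim_{k\to+\infty}\frac{d^B_\Omega(p_0,p_k)}{d^K_\Omega(p_0,p_k)}=0.$$

$(2)$ For every bounded domain $D\subset\C$ and every $\zeta_0\in D$, there are germs $\Phi_k$ of biholomorphic maps at $(\zeta_0,-1)$, with values in $\Omega$, such that every derivative of $\Phi_k^*K_\Omega$ at $(\zeta_0,-1)$ converges to the same derivative of $K_{D\times\HH}$.
\end{Theorem}

\begin{Remark}
The dimension is the least possible, since $b\asymp\kappa\asymp1/\delta$ on smooth bounded plane domains. By \cite{Cat}, a point of infinite type cannot be avoided. The proof gives no rate in $(1)$, and does not decide whether the exact order of B\l ocki's bound is attained in $\C^2$.
\end{Remark}

The short curves in $(1)$ come from a half-plane bundle over an annulus of large modulus. In $\C^2$ a small annulus in a pseudoconvex boundary is filled in by a disc, so we replace the annulus by a Riemann surface of large genus that has almost the same $L^2$ holomorphic forms and does fit into the boundary. This surface is built by a tower of infinite cyclic covers, a device borrowed from topology (see \cite{Ho}). Adding small truncated logarithms to a defining function is a familiar way to make examples (see e.g. \cite{FL}), and localization of the Bergman kernel to sublevel sets of a Green function appears in \cite{He99,Bl}.

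\subsection{Applications}
Let $\Omega$ be the domain of Theorem \ref{t:main}.

\subsubsection{The questions of Diederich--Ohsawa and Chen}

\begin{Corollary}\label{c:dist}
The domain $\Omega$ has positive hyperconvexity index, and neither \eqref{e:DO} nor \eqref{e:Chen} holds near $o$ for any $c>0$. Moreover, $\kappa_\Omega/b_\Omega$ is unbounded.
\end{Corollary}

\subsubsection{Curvature of the Bergman metric}

\begin{Corollary}\label{c:curv}
The holomorphic sectional curvature of $b_\Omega$ is not bounded below.
\end{Corollary}

For domains in $\C^3$ this is the result of \cite{He07}. For plane domains with irregular boundary see \cite{Di}.

\section{Preparations}

\subsection{$L^2$ methods}
We use three standard facts (see \cite{JP}).

(F1) If $V\subset Z$ is open, then $K_Z\le K_V$ and $b_Z^2K_Z\le b_V^2K_V$.

(F2) If $V_\nu\subset Z$ are open and every compact subset of $Z$ lies in $V_\nu$ for large $\nu$, then $K_{V_\nu}\to K_Z$ (Ramadanov).

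(F3) If $\Phi_\nu:V\to Z_\nu$ are open holomorphic embeddings and $\Phi_\nu^*K_{Z_\nu}$ converges pointwise, then it converges locally uniformly with all derivatives. This is Montel's theorem for the kernels in two variables, which are determined by their diagonals.

The next lemma is \cite[Theorem 1.8]{GMY} for the trivial line bundle, the gain $c\equiv1$ and the maximal ideal at $q$ (see also \cite{Guan}).

\begin{Lemma}\label{l:concave}
Let $\Psi<0$ be plurisubharmonic on a pseudoconvex domain $\Omega\subset\C^n$. Assume that $\Psi(q)=-\infty$ and that $e^{-\Psi}$ is not integrable near $q$. Put
$$G(t)=\inf\Big\{\int_{\{\Psi<-t\}}|f|^2:\ f\in\mathcal O(\{\Psi<-t\}),\ f(q)=1\Big\}.$$
If $G\not\equiv+\infty$, then $G(-\log r)$ is concave on $(0,1]$ and tends to $0$ as $r\to0$. In particular $K_\Omega(q)\ge e^{-t}K_{\{\Psi<-t\}}(q)$ for all $t\ge0$.
\end{Lemma}

It gives a localization that is uniform over all domains.

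\begin{Lemma}\label{l:local}
For every $a>0$ there is $\tau\in(0,1)$ with the following property. Let $\Omega\subset\C^n$ be a pseudoconvex domain, let $V\subsetneq\Omega$ be open, and let $f:V\to\HH$ be holomorphic with $\{|f|\le1\}$ closed in $\Omega$. Then
$$K_\Omega\ge e^{-a}K_V\quad\text{and}\quad\kappa_\Omega\ge e^{-a}\kappa_V\qquad\text{on }\{|f|\le\tau\}.$$
\end{Lemma}

\begin{proof}
Let $|f(q)|\le\tau$, and put
$$\Psi_0=2\log|f-f(q)|-2\log|f+\overline{f(q)}|-2a\re\sqrt{-f}.$$
No component of $V$ is closed in $\Omega$, so $f\not\equiv f(q)$ on each of them. We have $|f/2|^{1/2}\le\re\sqrt{-f}\le|f|^{1/2}$. Hence $\Psi_0<0$ on $V$, $\Psi_0<-a$ on $\{|f|\ge\frac12\}$, and $\Psi_0>-a$ on $\{|f|=\frac1{16}\}$ if $\tau$ is small in terms of $a$.

Let $\Psi$ be $\Psi_0$ on $\{|f|\le\frac1{16}\}$, $\max\{\Psi_0,-a\}$ on the rest of $V$, and $-a$ on $\Omega\setminus V$. It is a negative plurisubharmonic function, $\{\Psi<-a\}\subset V$, and $e^{-\Psi}$ is not integrable near $q$. Lemma \ref{l:concave} gives the first inequality. If $\varphi:\Delta_1\to\Omega$ is holomorphic and $\varphi(0)=q$, then $\Psi\circ\varphi(\xi)\le2\log|\xi|$ by the maximum principle. So $\varphi(\Delta_{e^{-a}})\subset V$, which gives the second.
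\end{proof}

\subsection{Riemann surfaces in the boundary}
Fix a smooth convex function $\vartheta\ge0$ on $\mathbb R$ whose zero set is $(-\infty,1]$. If $Q$ is a holomorphically convex compact subset of a Stein manifold, there is a smooth plurisubharmonic function $\Theta_Q\ge0$ that vanishes exactly on $Q$ and is strictly plurisubharmonic elsewhere. Indeed, by \cite[Theorem 5.1.6]{Hor} there are smooth strictly plurisubharmonic functions $\psi_j$, negative on $Q$ and positive outside shrinking neighborhoods of $Q$. Take $\sum\eps_j\vartheta(1+\psi_j)$ with small $\eps_j>0$.

Let $R$ be an open Riemann surface and $0\not\equiv g\in\mathcal O(R)$. Put
$$R_g=\{(x,v)\in R\times\C:e^v=g(x)\},$$
and denote its two projections by $\pi$ and $\log g$. For $\eps>0$ define
\begin{equation}\label{e:iota}
F(x,u)=g(x)e^{u/\eps},\qquad\iota_\eps(y,u')=\big(\pi(y),\,u'-\eps\log g(y)\big).
\end{equation}
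Then $\iota_\eps$ maps $R_g\times\Delta_\eps$ biholomorphically onto the \emph{tube} $F^{-1}(\exp\Delta_1)\subset R\times\C$. We use $(y,u')$ as coordinates on the tube. There
\begin{equation}\label{e:tube}
F=e^{u'/\eps},\qquad\re u'=\re u+\eps\log|g(x)|.
\end{equation}

\begin{Definition}
Let $\mathcal R$ be the smallest class of connected open Riemann surfaces that contains $\C$ and contains, together with $R$,

$(i)$ every domain $R'\subset R$ such that $R\setminus R'$ has no compact component;

$(ii)$ every component of every $R_g$.
\end{Definition}

Since $H^1(R,\mathcal O)=0$, every class in $H^1(R,\Z)$ is represented by $dg/(2\pi ig)$ with $g$ nowhere zero. So $\mathcal R$ is closed under connected infinite cyclic covers.

\begin{Definition}
Let $\rho$ be smooth and plurisubharmonic on an open set $N\subset\C^2$, and let $X\subset R$ be compact. A \emph{flat box} for $\rho$ over $(R,X)$ is a number $r>0$ together with a holomorphic embedding into $N$ of a neighborhood $W$ of $X\times\overline\Delta_r$ in $R\times\C$, such that $\rho-\re u$ vanishes on $X\times\overline\Delta_r$ and is positive and strictly plurisubharmonic on the rest of $W$.
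\end{Definition}

We identify $W$ with its image. By a \emph{small perturbation} of $\rho$ we mean a function $\rho'$ such that $\rho'-\rho$ has compact support in $N$ and can be taken arbitrarily small in any prescribed $C^k$ norm.

\begin{Proposition}\label{p:box}
Assume that $\rho$ has a flat box over $(\C,\overline\Delta_1)$. For every $R\in\mathcal R$ and every holomorphically convex compact set $X\subset R$, a small plurisubharmonic perturbation of $\rho$ has a flat box over $(R,X)$.
\end{Proposition}

\begin{proof}
Given a flat box, let $\theta\in C_c^\infty(W)$ be $1$ near $X\times\overline\Delta_r$. If $\sigma$ is smooth, plurisubharmonic and $C^2$ small on $\supp\theta$, then $\rho+\theta\sigma$ is plurisubharmonic. We argue by induction on the construction of $R$.

If $R=\C$, rescale so that $X\subset\Delta_1$, take $\sigma=\eps\Theta_{X\times\overline\Delta_{r/2}}$, and shrink $W$. If $R'\subset R$ is as in $(i)$, then $\mathcal O(R')$-convex compact sets are $\mathcal O(R)$-convex by Runge's theorem \cite[\S25]{Fo}, and we only have to shrink $W$.

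Let $R'$ be a component of $R_g$ and let $X'\subset R'$ be holomorphically convex. Choose a holomorphically convex $X\subset R$ with $\pi(X')\subset X^\circ$. By induction we may assume that $\rho$ has a flat box over $(R,X)$. Let $\lambda$ be a regularized maximum of $\log|g|$ and a constant, so that $\lambda$ is smooth and subharmonic, and $\lambda=\log|g|$ near $\pi(X')$. For small $\eps$, the set $Q=\iota_\eps(X'\times\overline\Delta_{\eps/2})$ lies in $X^\circ\times\Delta_r$.

The set $Q$ is holomorphically convex in the tube. The tube is Runge in $R\times\C$, being the preimage under $F$ of a simply connected domain. So $\Theta_Q$ exists on $R\times\C$. Take $\sigma=\eps\lambda+\eps'\Theta_Q$ with $\eps'$ small. By \eqref{e:tube}, $\rho+\theta\sigma=\re u'+\eps'\Theta_Q$ near $Q$. Thus $\iota_\eps$ gives a flat box over $(R',X')$.
\end{proof}

\subsection{Approximation of plane domains by surfaces in $\mathcal R$}\label{s:caps}
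Call a bounded plane domain \emph{regular} if its boundary consists of finitely many disjoint real-analytic Jordan curves. Let $D$ be regular, and let $E$ be a union of equally spaced parallel lines that meets every component of $\C\setminus\overline D$. We normalize $E=\mathbb R+i\pi(\Z+\frac12)$ by an affine change of the coordinate $\zeta$. For a large integer $\nu$, the \emph{slits} are the segments
$$I=\big[\log((4m+1)\pi)-\nu,\ \log((4m+3)\pi)-\nu\big]+i\pi(l+\tfrac12),\qquad m\ge0,\ l\in\Z.$$
Let $B_I$ be the disc with the same center as $I$ and radius $\frac34|I|$. Near $\overline D$ the closed discs $\overline{B_I}$ are disjoint, and their radii tend to $0$ uniformly as $\nu\to+\infty$. Let $I_1,\dots,I_n$ be the slits with $\overline{B_I}\subset D$, and write $B_k=B_{I_k}$. The set $O_0=D\setminus\bigcup I$, where the union is over all slits, is connected for large $\nu$, because $E\cap\partial D$ is finite.

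\begin{Lemma}\label{l:caps}
For large $\nu$ there is $R_\nu\in\mathcal R$ which is obtained from $O_0$ by attaching, for each $k$, a bordered Riemann surface $C_k$ whose only boundary circle is glued to the two banks of $I_k$. Every $L^2$ holomorphic $1$-form on $O_k:=(B_k\setminus I_k)\cup C_k$ is exact on $B_k\setminus I_k$.
\end{Lemma}

\begin{proof}
The curve $L_0=\{(z,\zeta):z^2=1+\exp e^{\zeta+\nu}\}$ is in $\mathcal R$: apply $(ii)$ with $e^v=z^2-1$, and then with $e^{\zeta}=e^{-\nu}v$. It is a double cover of the $\zeta$-plane, branched exactly at the ends of the slits. Over the complement of the slits it has two sheets, and we regard $O_0$ as part of the first. Each slit lifts to a circle that joins the two sheets. Let $c_k$ be the circle over $I_k$. The set $L_0\setminus\bigcup c_k$ is connected, because other slits remain.

Suppose that $L_{k-1}\in\mathcal R$ contains a distinguished copy of $L_0\setminus(c_1\cup\dots\cup c_{k-1})$. In this copy, $c_k$ does not separate $L_{k-1}$. Cut $L_{k-1}$ along this one circle, and glue copies of the result, indexed by $\Z$, into a chain $L_k$. This is a connected infinite cyclic cover, so $L_k\in\mathcal R$. Keep the distinguished copy in the piece of index $0$. The pieces of positive index form a surface $C_k$ attached to the first sheet along $I_k$. Those of negative index form a surface $C_k'$ attached to the second sheet. Later cuts meet neither. In $L=L_n$, put $R_\nu=O_0\cup\bigcup C_k$.

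The second sheet, the sets $C_k'$ and the uncut circles form a connected subset of $L\setminus R_\nu$ that is not relatively compact. The rest of $L\setminus R_\nu$ is the part of the first sheet outside $D$. Each of its points can be joined to that subset within $L\setminus R_\nu$, because for large $\nu$ every component of $\C\setminus D$ contains a slit. Hence $R_\nu\in\mathcal R$ by $(i)$.

Next, each $L_k$ is parabolic: it has functions $\chi\in C_c^\infty$, with $0\le\chi\le1$, equal to $1$ on any given compact set and with $\|d\chi\|$ arbitrarily small. For $L_0$, pull such functions back from $\C$. On $L_k$ there is a smooth function $h$ that increases by $1$ under the deck transformation, with $dh$ the lift of a compactly supported form $\alpha$. Let $\chi$ be a cutoff on $L_{k-1}$, and let $\theta\in C_c^\infty(-2,2)$ be a cutoff equal to $1$ on $[-1,1]$. Then $\theta(h/m)\chi$ has compact support in $L_k$, and its Dirichlet integral is at most $C(\|\alpha\|^2/m+m\|d\chi\|^2)$. Choose first $m$ and then $\chi$.

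Finally, let $\omega$ be an $L^2$ holomorphic form on $O_k$, and let $\chi$ be a cutoff on $L$ equal to $1$ near $\partial B_k$. The period of $\omega$ around $I_k$ is $\pm\int_{O_k}d\chi\wedge\omega$ by Stokes' theorem, so it is zero.
\end{proof}

Let $P\subset D\setminus E$ be finite. Let $\mathcal F\to D\setminus P$ be a flat bundle whose fiber $\mathbb F$ is a countable disjoint union of half-planes. Thus the transition maps are locally constant with values in $\operatorname{Aut}\mathbb F$. A flat trivialization over each $B_k$ extends $\mathcal F|_{O_0\setminus P}$ to a flat bundle $\mathcal F_\nu\to R_\nu\setminus P$ that is trivial over each $O_k$, $k\ge1$.

\begin{Proposition}\label{p:approx}
As $\nu\to+\infty$, $K_{\mathcal F_\nu}\to K_{\mathcal F}$ over $D\setminus(E\cup P)$, locally uniformly with all derivatives.
\end{Proposition}

\begin{proof}
By Fubini's theorem, $A^2(\mathcal F)$ and $A^2(\mathcal F_\nu)$ are the spaces of $L^2$ holomorphic $1$-forms on the base with values in the flat unitary bundle with fiber $A^2(\mathbb F)$.

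Let $\omega$ be such a form on $O_0\setminus P$ with $\omega=df_k$ on each $B_k\setminus I_k$. Normalize $f_k$ to have mean zero on the annulus in $B_k$ with radii $\frac58|I_k|$ and $\frac34|I_k|$. Let $\chi_k$ be a smooth radial function that increases from $0$ to $1$ inside this annulus, with $|d\chi_k|\le C/|I_k|$. Define $\omega'=d(\chi_kf_k)$ on $B_k$ and $\omega'=\omega$ elsewhere. Then $\omega'$ is closed and vanishes near each $I_k$. By the Poincar\'e inequality,
\begin{equation}\label{e:Poincare}
\|\omega'\|_{L^2(B_k)}\le C\|\omega\|_{L^2(B_k)}
\end{equation}
with an absolute constant. Note that the area of $\bigcup B_k$ tends to $0$.

\emph{Upper bound.} Let $\omega_\nu\in A^2(\mathcal F_\nu)$ have norm $1$. After passing to a subsequence, $\omega_\nu$ converges weakly in $L^2(D)$ to a $(1,0)$-form $\omega$ with $\|\omega\|\le1$, and pointwise on the total space over $D\setminus(E\cup P)$. By Lemma \ref{l:caps}, applied to each component in an orthonormal basis, the forms $\omega_\nu'$ are defined. They are bounded in $L^2$ and differ from $\omega_\nu$ only on $\bigcup B_k$, so they have the same weak limit. On any open set relatively compact in $D\setminus P$ they are closed for large $\nu$. So $\omega$ is closed, hence holomorphic, on $D\setminus P$. This gives $\limsup K_{\mathcal F_\nu}\le K_{\mathcal F}$.

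\emph{Lower bound.} Let $\omega\in A^2(\mathcal F)$. Extend $\omega$ and $\omega'$ from $O_0\setminus P$ to $R_\nu\setminus P$ by zero. Then $\omega'$ is closed, and $\|\omega'-\omega\|\to0$ by \eqref{e:Poincare}. Let $\alpha$ be the orthogonal projection of $\omega'$ to the closure of $dC_c^\infty$. The form $h=\omega'-\alpha$ is closed and coclosed. So $h^{1,0}$ is holomorphic and $h^{0,1}\perp\alpha^{0,1}$. Stokes' theorem gives $\|\alpha^{1,0}\|=\|\alpha^{0,1}\|$. Therefore
$$\|\alpha^{1,0}\|\le\|(\omega')^{0,1}\|\le\|\omega'-\omega\|,$$
and $\|h^{1,0}-\omega\|\to0$. This gives $\liminf K_{\mathcal F_\nu}\ge K_{\mathcal F}$. Now apply (F3).
\end{proof}

\section{Properties of the model domain}

For $M\ge10$, put $s=\log(36/|v|^2)$, $t=-\re u$ and
$$\mathcal A=\{(v,u)\in\C^2:\ 0<s<M,\ t+s/M>0\}.$$
The following lemma is proved in the appendix.

\begin{Lemma}\label{l:annulus}
In the region $1\le s\le M/2$, $1/M\le t\le1$, the $b_{\mathcal A}$-length of each of the following curves is bounded by an absolute constant:

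$(a)$ a radial segment in $v$, with $u$ fixed;

$(b)$ a circle $\{s=\mathrm{const}\}$, with $u$ fixed;

$(c)$ a segment on which only $t$ varies, with $s=M/2$.
\end{Lemma}

These curves decrease $t+s/M$ by a factor of order $M$ within bounded length. We now make this step periodic. Let $v_\pm=-1\pm i\pi$, let $s_0=\log\frac{36}{1+\pi^2}\in(1,2)$ be the value of $s$ at $v_\pm$, and put
$$\Lambda=\frac{M+s_0}{1+s_0}.$$
The function $\ell(v)=2\re\int_{i\infty}^ve^{\xi^2}\frac{d\xi}\xi$ is single-valued and even, and $\ell-\log|v|^2$ is harmonic on $\C$. In every vertical strip, $\ell=O(e^{-(\im v)^2})$ at infinity. Define
\begin{gather*}
\phi_0(v)=\frac1M\sum_{j\in\Z}\Lambda^{-j}\ell(v-2\pi ij),\\
\hat D=\{\re v<6\}\setminus\bigcup_{j\in\Z}\{|v-2\pi ij|\le6e^{-M/2}\},\\
\mathcal D=\{(v,u)\in\hat D\times\C:\ \re u+\phi_0(v)<0\}.
\end{gather*}
The domain $\mathcal D$ is pseudoconvex and has the automorphism $\mathcal T(v,u)=(v+2\pi i,u/\Lambda)$.

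\begin{Lemma}\label{l:period}
There is a curve $\gamma$ in $\mathcal D\cap\{\re v<0\}$ from a point $q$ to $\mathcal Tq$ whose $b_{\mathcal D}$-length is at most an absolute constant $C_0$.
\end{Lemma}

\begin{proof}
On $\{|v|<6\}$ we have $\phi_0=-s/M+\re f_0$ with $f_0$ holomorphic. So $(v,u)\mapsto(v,u+f_0(v))$ identifies $\mathcal D\cap\{|v|<6\}$ with $\mathcal A$.

For $|v_0|\le4$, the function $\Psi=2\log|v-v_0|-2\log|v+\bar v_0-12|$ is negative and plurisubharmonic on $\mathcal D$. Since $|v+\bar v_0-12|\le|v-v_0|+20$, we have $\{\Psi<-\log121\}\subset\{|v-v_0|<2\}$. Lemma \ref{l:concave} and (F1) give $b_{\mathcal D}\le11b_{\mathcal A}$ on $\{|v|\le4\}$.

We describe $\gamma$ in $\mathcal A$, with $\im u$ constant. Start at $v=v_-$, $t=1$. Move radially to $s=M/2$, decrease $t$ to $1/M$, turn through the negative real axis to the argument of $v_+$, and move radially to $v_+$. The length is bounded by Lemma \ref{l:annulus}.

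In the coordinates of $\mathcal D$, the function $-\re u-\phi_0$ has changed from $1+s_0/M$ to $(1+s_0)/M$, so it has been divided by $\Lambda$. As $\phi_0(v_+)=\phi_0(v_-)/\Lambda$, the same holds for $\re u$. Since $\Lambda\ne1$, we can choose the free imaginary constant so that it also holds for $\im u$.
\end{proof}

\begin{Proposition}\label{p:model}
There exist $R\in\mathcal R$, a function $g\in\mathcal O(R)$, and a harmonic function $\phi$ on $R_g$ with the following properties. Let $T(x,v)=(x,v+2\pi i)$ on $R_g$. Then $\phi\circ T=\phi/\Lambda$, so that $\mathcal T(y,U)=(Ty,U/\Lambda)$ is an automorphism of
$$\mathcal M=\{(y,U)\in R_g\times\C:\ \re U+\phi(y)<0\}.$$
Moreover, there are an open set $\mathcal G\Subset\mathcal M$ and a curve $\gamma\subset\mathcal G$ from a point $q$ to $\mathcal Tq$, such that $K_{\mathcal G}\le2K_{\mathcal M}$ on $\gamma$ and the $b_{\mathcal G}$-length of $\gamma$ is at most $C_0+1$.
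\end{Proposition}

\begin{proof}
The domain $D=\exp(\hat D)\cup\{0\}$ is regular, and its only hole contains $1$. The map $\zeta=e^v$ makes $\mathcal D$ a flat bundle over $D\setminus\{0\}$ with fiber $\Z\times\HH$. Its flat coordinates are $u+f(v)$, where $f$ is holomorphic and $\re f=\phi_0$. Apply Proposition \ref{p:approx} with $P=\{0\}$ and $E=\{\re\zeta\in1+1000\Z\}$. The curve of Lemma \ref{l:period} lies over $\{|\zeta|<1\}$, away from $E$. So for large $\nu$ its length in $\mathcal D_\nu$ is less than $C_0+1$. Fix such a $\nu$ and put $R=R_\nu$. By (F2) and (F3), it remains to identify $\mathcal D_\nu$ with $\mathcal M$.

Choose a branch of $\log\zeta$ on each $B_k$. As $H^1(R,\mathcal O)=0$, we can write $\log\zeta=a_0-a_k$ on $O_0\cap O_k$ with $a_k\in\mathcal O(O_k)$. Put $g=\zeta e^{-a_0}$ on $O_0$ and $g=e^{-a_k}$ on $O_k$. Then $R_g$ agrees with $\hat D$ over $O_0$, through $\log g=v-a_0$, and is a trivial cover over the other $O_k$.

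Holomorphic functions on $R_g$ with $f\circ T=f/\Lambda$ are the sections of a holomorphic line bundle on the open Riemann surface $R\setminus\{0\}$, and its $H^1$ vanishes. Over $B_k$, choose $f_k$ with this equivariance and $\re f_k=\phi_0$. Write $f_k=a_0'-a_k'$ with $a_k'$ a section over $O_k$. Let $u_k=u+f_k$ be the flat coordinate over $O_k$. Then $U=u+a_0'=u_k+a_k'$ and $\phi=\phi_0-\re a_0'=-\re a_k'$ are globally defined, and they give an identification compatible with $\mathcal T$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

\subsection{Admissible functions}
Let $\rho_*(z,w)=\re w+\vartheta(|z|^2+|w|^2)$ and $p_0=(0,-\frac12)$. The convex set $\{\rho_*\le1\}$ is compact; fix an open ball $\mathbb B$ that contains it. Call $\rho\in C^\infty(\overline{\mathbb B})$ \emph{admissible} if $\|\rho-\rho_*\|_{C^2}<\eps_*$ and the complex Hessian of $\rho$ is semipositive on $\{\rho\le0\}$.

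On $\{\rho_*\ge-\frac14\}$, convexity gives $(p-p_0)\cdot\nabla\rho_*(p)\ge\frac14$. We fix $\eps_*$ so small that admissible functions increase along rays from $p_0$ on this set. Then $\Omega=\{\rho<0\}$ is a smooth bounded pseudoconvex domain, and $|\rho|\asymp\delta$ uniformly. With constants independent of $\rho$, we have
\begin{equation}\label{e:uniform}
K_\Omega\ge c_*\rho^{-2},\qquad d^B_\Omega(p_0,p)\le C(a)\ \text{ if }\rho(p)\le-a<0.
\end{equation}
The first is the estimate $K_\Omega\ge c\delta^{-2}$ of Ohsawa--Takegoshi \cite{OT}, where $c$ depends only on the diameter and on the radius of exterior tangent balls. For the second, apply (F1) to balls of a fixed radius centered on the segment $[p_0,p]$.

In the next two propositions, $N\Subset\mathbb B\setminus\{p_0\}$ is open, and $\rho$ is a smooth plurisubharmonic function on $N$ with a flat box over $(\C,\overline\Delta_1)$. A \emph{domain for} a perturbation $\rho'$ is a set $\Omega=\{\tilde\rho<0\}$, where $\tilde\rho$ is admissible and $\tilde\rho=\rho'$ on $N$.

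\subsection{Limits of Bergman kernels}

\begin{Proposition}\label{p:jets}
Let $D$ be regular, $\zeta_0\in D$ and $m\ge1$. There is a small perturbation $\rho'$ of $\rho$, with semipositive complex Hessian, such that every domain $\Omega$ for $\rho'$ has the following property. For some biholomorphic germ $\Phi$ at $(\zeta_0,-1)$, the derivatives of order at most $m$ of $\Phi^*K_\Omega-K_{D\times\HH}$ at this point are less than $1/m$ in modulus.
\end{Proposition}

\begin{proof}
Choose $E\not\ni\zeta_0$ as in Section \ref{s:caps}. By Proposition \ref{p:approx}, $K_{R_\nu\times\HH}\to K_{D\times\HH}$ near $(\zeta_0,-1)$. Let $X\subset R_\nu$ be a large holomorphically convex compact set, and let $\rho'$ have a flat box over $(R_\nu,X)$, by Proposition \ref{p:box}.

Choose an open set $Y\supset X$ with $Y\times\overline\Delta_r\Subset W$. Then $\rho'>0$ on $\partial Y\times\overline\Delta_{2r_1}$ for small $r_1>0$. So Lemma \ref{l:local} applies to $V=\Omega\cap(Y\times\Delta_{2r_1})\subset R_\nu\times\HH$ and $f=u/r_1$. Also $V\supset X^\circ\times(\HH\cap\Delta_{r_1})$. For $\Phi_\eps(x,U)=(x,\eps U)$, Lemma \ref{l:local}, (F1) and (F2) give
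$$K_{R_\nu\times\HH}-o(1)\le\Phi_\eps^*K_\Omega\le K_{X^\circ\times\HH}+o(1)\qquad(\eps\to0),$$
uniformly near $(\zeta_0,-1)$ and uniformly in $\Omega$.

Let $\nu\to+\infty$, with $X=X(\nu)$ large enough and $\eps=\eps(\nu)$ small enough. Then $\Phi_\eps^*K_\Omega\to K_{D\times\HH}$ on a fixed neighborhood of $(\zeta_0,-1)$, for any choice of the domains. By (F3), the derivatives converge as well.
\end{proof}

\subsection{Short curves}

\begin{Proposition}\label{p:short}
Let $m\ge1$. There is a small perturbation $\rho'$ of $\rho$, with semipositive complex Hessian on $\{\rho'\le0\}$, such that every domain $\Omega$ for $\rho'$ contains a point $p\in N$ with $d^B_\Omega(p_0,p)<\frac1m d^K_\Omega(p_0,p)$.
\end{Proposition}

\begin{proof}
Fix $M$ with $\log\Lambda>2m(4C_0+5)$, and take $R,g,\phi,\mathcal M,\mathcal G,\gamma,q$ from Proposition \ref{p:model}. Choose an open set $Y\Subset\{g\ne0\}$ that contains the projection of $\overline{\mathcal G}$ to $R$, and a holomorphically convex compact set $X$ with $\overline Y\subset X^\circ$. By Proposition \ref{p:box}, we may assume that $\rho$ has a flat box over $(R,X)$. Let $\lambda\ge\log|g|$ be smooth and subharmonic on $R$, with equality on $Y$. Let $\psi$ be smooth and strictly subharmonic on $R$.

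A number $\eta\in(0,1)$ will be fixed in Step 4. For a large integer $J$, put
$$\eps=\frac r{2\pi(1+\eta)J},\qquad\mu=\Lambda^{-(1+3\eta)J}.$$
All constants below are independent of $J$ and $\Omega$, and $o(\cdot)$ refers to $J\to+\infty$.

\medskip
\emph{Step 1: The perturbation.}
Choose a cutoff $\theta\in C_c^\infty(W\cap\{|u|<\frac{1+2\eta}{1+\eta}r\})$ that is $1$ near $\overline{W_1}$, where $W_1$ is an open neighborhood of $X\times\overline\Delta_r$. Let $l=\max_{\supp\theta}|\lambda|$. Let $\theta_1\in C_c^\infty(\Delta_{3/4})$ be $1$ on $\Delta_{1/2}$. Let $\theta_2\in C^\infty(\mathbb R)$ be $1$ on $(-\infty,l+2]$ and $0$ on $[l+3,+\infty)$. In the notation of \eqref{e:iota}, define
\begin{gather*}
\sigma=\mu\,\theta_1(u'/\eps)\,\phi(y)+A\Lambda^{-\eta J}|F-1|^2e^{\psi(x)},\\
\rho'=\rho+\theta\cdot\big(\eps\lambda(x)+\theta_2(\re u/\eps)\,\sigma\big).
\end{gather*}
Here $A>0$, and the first term of $\sigma$ is extended by zero outside the tube.

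Consider the set $\Sigma=\supp\theta\cap\{\re u\le(l+3)\eps\}$. On the part of $\Sigma$ in the tube, we have $\log|g|\ge-l-4$ and $|\im\log g|\le1+2\pi(1+2\eta)J$. So $y=T^jy'$, where $y'$ lies in a fixed compact set and $|j|\le(1+2\eta)J$. It follows that on $\Sigma$ each derivative of $\sigma$ in the variables $(x,u/\eps)$ is $O(\Lambda^{-\eta J})$. Since $\eps\asymp1/J$, we get $\rho'\to\rho$ in $C^\infty$.

The first term of $\sigma$ is pluriharmonic except where $\frac12\le|u'/\eps|\le\frac34$. The function $|F-1|^2e^\psi$ is plurisubharmonic. On that exceptional set it is a fixed, strictly plurisubharmonic function of $(x,u'/\eps)$. So we can fix $A$, independent of $J$, such that the complex Hessian of $\sigma$ is semipositive on $\Sigma$.

Where $\re u\ge(l+1)\eps$ in $W$, we have $\rho'\ge\eps-O(\Lambda^{-\eta J})>0$. Thus $\theta_2=1$ near $W\cap\{\rho'\le0\}$. Also $\rho$ is strictly plurisubharmonic on the compact set $\supp\theta\setminus W_1$. Hence, for large $J$, the complex Hessian of $\rho'$ is semipositive on $\{\rho'\le0\}$.

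\medskip
\emph{Step 2: Localization to the tube.}
Let $\Omega$ be a domain for $\rho'$, and put $V=\Omega\cap W_1\cap\{|u'|<\eps/2\}$. At points of $\overline{W_1}\cap\{|u'|<\eps/2\}$ where $\theta_2=1$, equation \eqref{e:tube} gives
\begin{equation}\label{e:rho}
\rho'=\re u'+\mu\phi+(\rho-\re u)+\eps(\lambda-\log|g|)+A\Lambda^{-\eta J}|F-1|^2e^\psi.
\end{equation}
The last three terms are nonnegative. At these points $|\mu\phi|<\beta$, where $\beta=C\Lambda^{-\eta J}$ for a constant $C\ge1$. So
$$h=-\re u'-\mu\phi$$
is positive and pluriharmonic on $V$, and $f=4(u'-\beta)/\eps$ maps $V$ into $\HH$.

The function $\rho-\re u$ has a positive minimum on $\partial W_1$. By \eqref{e:rho}, $\Omega$ does not meet $\partial W_1\cap\{|u'|<\eps/2\}$ for large $J$. Since $|f|\le1$ implies $|u'|\le\eps/3$, the set $\{|f|\le1\}$ is closed in $\Omega$. Lemma \ref{l:local} gives an absolute constant $\tau>0$ with
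\begin{equation}\label{e:loc}
K_\Omega\ge\tfrac12K_V,\qquad\kappa_\Omega\ge\tfrac12\kappa_V\qquad\text{on }\{|f|\le\tau\}.
\end{equation}

\medskip
\emph{Step 3: A chain of $2J$ curves.}
For $|j|\le J$, put $\Phi_j(y,U)=\iota_\eps(T^jy,\mu\Lambda^{-j}U)$. Then $\Phi_j\circ\mathcal T=\Phi_{j+1}$, and $\Phi_j^{-1}(V)\subset\mathcal M$ because $h>0$. On $\Phi_j(\overline{\mathcal G})$ we have, uniformly in $j$,
$$x\in Y,\qquad u'=O(\mu\Lambda^{-j})=O(\Lambda^{-3\eta J}),\qquad|u|\le\frac r{1+\eta}+O(\eps).$$
So this set lies in $Y\times\Delta_r$, and $\theta_2=1$ on it. By \eqref{e:rho},
$$\rho'\circ\Phi_j=\mu\Lambda^{-j}\big(\re U+\phi(y)+o(1)\big)<0\qquad\text{on }\overline{\mathcal G}.$$
Thus $\Phi_j(\mathcal G)\subset V\cap\{|f|<\tau/2\}$ for large $J$. On $\gamma$, inequality \eqref{e:loc} gives
$$\Phi_j^*K_\Omega\ge\tfrac12K_{\mathcal M}\ge\tfrac14K_{\mathcal G},$$
and hence $\Phi_j^*b_\Omega\le2b_{\mathcal G}$ by (F1). Put $q_j=\Phi_j(q)$. The curve $\Phi_j(\gamma)$ joins $q_j$ to $q_{j+1}$, so
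\begin{equation}\label{e:chain}
d^B_\Omega(q_{-J},q_J)\le4(C_0+1)J.
\end{equation}

\medskip
\emph{Step 4: From $p_0$ to the start of the chain.}
Let $O\Subset Y$ be a coordinate disc centered at the projection $x_q$ of $q$. On $O$, use the branches of $\log g$ and $\phi$ that belong to $q_{-J}$. Then $\mu\phi=\re e$ with $e$ holomorphic and $e=O(\Lambda^{-3\eta J})$. We normalize $\im e$ so that the coordinate
$$\xi=u+\eps\log g(x)+e(x)$$
takes a real value $-t_1$ at $q_{-J}$. Here $t_1$ is a fixed positive multiple of $\Lambda^{-3\eta J}$.

Put $t_0=\eta r/4$. For $t\in[t_1,t_0]$, consider the bidisc $P_t=\{x\in O,\ |\xi+t|<t/2\}$. For large $J$ it lies in $O\times\Delta_r$, and $\rho'-\re\xi=\sigma-\re e$ on it. This difference is $O(\Lambda^{-\eta J}t^2/\eps^2)$ if $t\le\eps/4$, and is $O(\Lambda^{-\eta J})$ otherwise. In both cases it is $o(t)$, uniformly in $t$. So $P_t\subset\Omega$, and $|\rho'|\le2t$ at the center of $P_t$.

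The change from $(x,u)$ to $(x,\xi)$ has Jacobian $1$. By \eqref{e:uniform} and (F1), we get $b_\Omega(\partial/\partial\xi)\le C_1/t$ at the center of $P_t$. The constant $C_1$ depends only on $c_*$, $O$ and the flat box, and not on $\eta$. Fix $\eta$ with $3C_1\eta\log\Lambda\le\frac12$. Then the segment of centers has length at most $C_1\log(t_0/t_1)\le J/2+O(1)$. It joins $q_{-J}$ to a point where $\rho'\le-t_0/2$. By \eqref{e:uniform} and \eqref{e:chain}, for large $J$,
\begin{equation}\label{e:upper}
d^B_\Omega(p_0,q_J)\le(4C_0+5)J.
\end{equation}

\medskip
\emph{Step 5: The Kobayashi distance.}
Every curve from $p_0$ to $q_J$ has a final arc $\Gamma\subset\{|f|\le\tau\}$ that starts on $\{|f|=\tau\}$. By Harnack's inequality on discs, a positive pluriharmonic function $H$ on $V$ satisfies $|\partial H|\le H\kappa_V$. We apply this to $h$ and to $-\re f$. With \eqref{e:loc}, it gives
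$$|d\log h|\le4\kappa_\Omega,\qquad|df|\le4|\re f|\,\kappa_\Omega\qquad\text{on }\Gamma.$$

Suppose that $h\ge\beta$ at some point of $\Gamma$. Since $h(q_J)$ is a fixed multiple of $\mu\Lambda^{-J}$, the Kobayashi length of $\Gamma$ is at least $\frac14(2+2\eta)J\log\Lambda-O(1)$.

Suppose instead that $h<\beta$ on $\Gamma$. Then $|\re f|=4(\beta+h+\mu\phi)/\eps\le12\beta/\eps$ on $\Gamma$, while $f$ changes by at least $\tau/2$. So the length is at least $\tau\eps/(96\beta)$, which grows exponentially in $J$.

In both cases, $d^K_\Omega(p_0,q_J)\ge\frac12J\log\Lambda$ for large $J$. By \eqref{e:upper} and the choice of $M$, the point $p=q_J$ has the required property.
\end{proof}

\subsection{Construction of the domain}
For $k\ge1$, let $Q_k$ be the closed bidisc with center $(0,i4^{-k})$ and radius $4^{-k}/8$, and let $N_k$ be the open bidisc with the same center and twice the radius. Then
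$$N_k\subset\{\tfrac34\,4^{-k}<|p|<\tfrac32\,4^{-k}\}.$$
The compact set $Q=\{0\}\cup\bigcup Q_k$ is polynomially convex. Indeed, by Runge's theorem in $w$, its hull lies in the union of $Q_1,\dots,Q_k$ and the convex hull of the rest of $Q$, for every $k$. For small $\eps_0>0$, the function $\rho_*+\eps_0\Theta_Q$ is admissible. On each $N_k$ it has a flat box over $(\C,\overline\Delta_1)$, with $u=w-i4^{-k}$.

The Taylor series of the kernels $K_{D\times\HH}$ at the points $(\zeta_0,-1)$ form a subset of a separable metrizable space. By (F2) and (F3), those with $D$ regular are dense in this subset. Choose a dense sequence of them, given by pairs $(D_m,\zeta_m)$, in which every term occurs infinitely often. Apply Proposition \ref{p:short} on $N_{2m-1}$, and Proposition \ref{p:jets} with $(D_m,\zeta_m)$ on $N_{2m}$, both with the parameter $m$. If the perturbation on $N_k$ is small enough in $C^{k+2}$, we obtain an admissible function $\rho_1$.

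It remains to make it strictly plurisubharmonic. The function $\sigma_k(p)=\vartheta(4^{2k+1}|p|^2)\ge0$ is plurisubharmonic, vanishes on $N_i$ for $i>k$, and is strictly plurisubharmonic where $|p|>4^{-k}/2$. Define $\rho_{k+1}=\rho_k+\eps_k\sigma_k$ inductively, with small $\eps_k>0$.

Since $\rho_k=\rho_1$ on $N_k$, the domain $\Omega_k=\{\rho_k<0\}$ satisfies the conclusion of the proposition applied on $N_k$. There is a compact set $Q_k'\subset\Omega_k$ such that every domain between $Q_k'$ and $\Omega_k$ satisfies it too. For the derivatives of the kernel, and for the Bergman length of a fixed curve, this follows from (F2) and (F3). The Kobayashi distance can only increase in a subdomain.

Choose the $\eps_k$ so small that $\rho_k$ converges in $C^\infty$ to an admissible function $\rho$ that is negative on every $Q_k'$. Let $\Omega=\{\rho<0\}$ and $o=0$. Then $\rho$ is strictly plurisubharmonic on $\overline\Omega\setminus\{o\}$. The odd indices give $(1)$, and the even indices give $(2)$ by density. This proves Theorem \ref{t:main}. \qed

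\section{Proofs of Corollary \ref{c:dist} and Corollary \ref{c:curv}}

\begin{proof}[Proof of Corollary \ref{c:dist}]
The defining function is a negative plurisubharmonic exhaustion with $\rho\ge-C\delta$, so the hyperconvexity index is positive. Theorem \ref{t:main}$(1)$ contradicts \eqref{e:Chen}. Comparison with interior tangent balls gives $d^K_\Omega(p_0,p)\le\frac12\log(1/\delta(p))+C$, so it also contradicts \eqref{e:DO}. Finally, a bound $\kappa_\Omega\le Cb_\Omega$ would integrate to \eqref{e:Chen}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:curv}]
The curvature at a point depends continuously on the derivatives of the kernel up to order four. By Theorem \ref{t:main}$(2)$, it suffices to find bounded plane domains with arbitrarily negative Bergman curvature at some point. Annuli are known to have this property \cite{Di}. Indeed, let $D=\{|s|<M\}$ with $s=\log|\zeta|^2$. Then
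$$\pi|\zeta|^2K_D=\frac1{2M}+\sum_{k\ge1}\frac{k\cosh ks}{\sinh kM}.$$
With $a=2M/\sinh M$, we get $b_D^2=a(\cosh s+o(1))|d\zeta/\zeta|^2$ in $C^2$ near $s=0$, as $M\to+\infty$. The curvature at $s=0$ is of order $-1/a$, which tends to $-\infty$.
\end{proof}

\section{Appendix: Proof of Lemma \ref{l:annulus}}

By Laurent expansion and the Paley--Wiener theorem, the square integrable holomorphic functions on $\mathcal A$ are the sums $\sum_{k\in\Z}v^{k-1}\int_0^\infty\varphi_k(\xi)e^{\xi u/2}d\xi$ of finite norm. Plancherel's formula then shows that $4\pi^2|v|^2K_{\mathcal A}=S$, where
\begin{gather*}
S(s,t)=\sum_{k\in\Z}c_k(t)e^{-ks},\qquad c_k(t)=\int_0^\infty\xi e^{-\xi t}Q(k-\xi/M)\,d\xi,\\
Q(x)=\Big(\int_0^Me^{-xs}ds\Big)^{-1}=\frac x{1-e^{-Mx}}.
\end{gather*}
Thus $b_{\mathcal A}^2(v\partial_v)=\partial_s^2\log S$ and $b_{\mathcal A}^2(\partial_u)=\frac14\partial_t^2\log S$.

The function $Q$ is increasing. For $x\ge0$ it satisfies $x\le Q(x)\le x+1/M$ and $Q(-x)=e^{-Mx}Q(x)$. For $1/M\le t\le1$, $k\ge1$ and $i\in\{0,2\}$, it follows that
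\begin{equation}\label{e:ck}
\begin{gathered}
\partial_t^ic_k\le Ckt^{-2-i},\qquad\partial_t^ic_0\le C/M,\qquad\partial_t^ic_{-k}\le Cke^{-kM},\\
c_1\ge t^{-2}/C,\qquad c_0\ge1/(CM),
\end{gathered}
\end{equation}
with an absolute constant $C$. For the lower bound on $c_1$, restrict the integral to $\xi\le1/(2t)$, where $Q\ge\frac12$. In particular $c_k\le Ckc_1$ for $k\ge1$.

The number $\partial_s^2\log S$ is the variance of $k$ for the probabilities $P_k=c_ke^{-ks}/S$. So it is at most $\sum k^2P_k$, and at most $\sum(k-1)^2P_k$. Put $s_*=\log(c_1/c_0)$. For $1\le s\le M/2$, the bounds \eqref{e:ck} give
\begin{gather*}
\sum_{k\le-1}(k-1)^2P_k\le CMe^{-M/2},\qquad\sum_{k\ge0}k^2P_k\le Ce^{s_*-s},\\
\sum_{k\ge0}(k-1)^2P_k\le e^{s-s_*}+Ce^{-s}.
\end{gather*}
Therefore
$$\partial_s^2\log S\le C\big(e^{-|s-s_*|}+e^{-s}+Me^{-M/2}\big).$$
The square root of the right side is bounded by an absolute constant, and so is its integral over $[1,M/2]$. This proves $(a)$ and $(b)$.

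At $s=M/2$, the bounds \eqref{e:ck} give
$$\partial_t^2\log S\le\frac{\partial_t^2S}{c_0}\le CM\big(M^{-1}+M^4e^{-M/2}\big)\le C.$$
Since $t$ ranges over an interval of length less than $1$, this proves $(c)$. \qed

\end{document}
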